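# A constant eigengap suffices: optimal recovery of k clusters in nearly-linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Peng, Sun and Zanetti partition a graph into $k$ clusters in nearly-linear time when $\Upsilon=\lambda_{k+1}/\rho(k)=\tilde\Omega(k^5)$, with relative error $\tilde O(k^4/\Upsilon)$ per cluster. We give a nearly-linear time algorithm that needs only $\Upsilon$ to exceed an absolute constant. Its error is $O(1/\Upsilon)$ on every cluster, whatever the cluster sizes, and this is optimal. The algorithm also works under the strictly weaker hypothesis that $\lambda_{k+1}/\lambda_k$ exceeds an absolute constant. It then finds exactly $k$ disjoint sets of conductance $O(\lambda_k/\sqrt{\lambda_{k+1}})$ whose indicators approximately span the bottom eigenspace. No bound depends on $k$.

## 1. Introduction

Let $G=(V,w)$ be an undirected graph with $n$ vertices, $m$ edges, positive degrees $d_u$, and integer weights bounded by $\mathrm{poly}(n)$. Loops are allowed and count once in the degree. Write $\operatorname{vol}X=\sum_{u\in X}d_u$, $\partial X=w(X,V\setminus X)$ and $\phi(X)=\partial X/\operatorname{vol}X$.

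We use the inner product $\langle f,g\rangle=\sum_u d_uf(u)g(u)$. The normalized Laplacian $Lf(u)=d_u^{-1}\sum_v w_{uv}(f(u)-f(v))$ is self-adjoint, with eigenvalues $0=\lambda_1\le\dots\le\lambda_n\le2$. Fix $2\le k<n$ with $\lambda_{k+1}>0$, and let $P$ project onto the first $k$ eigenfunctions.

A *$k$-family* $S=(S_1,\dots,S_k)$ consists of $k$ disjoint nonempty sets. Let $Q_S$ be the orthogonal projection onto the span of their indicators. Minimizing $\max_i\phi(S_i)$ over $k$-families defines $\phi_k$, and minimizing over $k$-partitions defines $\rho(k)$. It is standard that $\lambda_k/2\le\phi_k\le\rho(k)$. Put $\Upsilon=\lambda_{k+1}/\rho(k)$.

### Previous results

**Recovery.** The error on an optimal cluster $S_i$ is $\operatorname{vol}(A_i\triangle S_i)/\operatorname{vol}S_i$, where $A_i$ is the corresponding output set.

| Work | Assumption | Error | Time |
|---|---|---|---|
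| Peng–Sun–Zanetti [1], Thm 1.2 | $\Upsilon=\Omega(k^3)$ | $O(k^3/\Upsilon)$ | polynomial |
| [1], Thm 1.3 | $\Upsilon=\tilde\Omega(k^5)$ | $\tilde O(k^4/\Upsilon)$ | $\tilde O(m)$ |
| Mizutani [3], improving [2] | $\Upsilon=\Omega(k)$ | $O(k/\Upsilon)$ | polynomial |
| Sinop [4] (stated for cardinalities) | $\Upsilon=\Omega(1)$ | $O(1/\sqrt\Upsilon)$ | polynomial |
| Macgregor–Sun [5] | $\Upsilon=\Omega(1)$, balanced clusters | $O(1/\Upsilon)$ on average | polynomial |
| Macgregor [6] | $\lambda_{k+1}=\Omega(1)$, $\rho(k)=O(\delta/\log(n/\delta))$, balanced clusters | $O(\delta)$ on average | $\tilde O(m/\delta^2)$ plus $k$-means |
| **This paper** | $\Upsilon=\Omega(1)$ | $O(1/\Upsilon)$ on every cluster | $\tilde O(m)$ |

**Cheeger inequalities.** Lee, Oveis Gharan and Trevisan [7] proved $\phi_k=O(k^2\sqrt{\lambda_k})$. Li [8] recently proved $\phi_k=O(\sqrt{\lambda_k\log k})$, which is sharp for general graphs.

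Two results exploit spectral gaps. Kwok et al. [9] give $\phi_k=O(k^7)\lambda_k/\sqrt{\lambda_{k+1}}$. Theorem 4.10 of [7] gives $(1-3\delta)k$ sets of conductance $O(\sqrt{\lambda_k/\delta^3})$ when $\lambda_{(1+\delta)k}/\lambda_k=\Omega(\delta^{-9}\log^2k)$.

**Approximating $\phi_k$.** Sun, Zhang and Zhou [10] improve a given $a$-approximation to a $(1+\eta)$-approximation when $\phi_{k+1}/\phi_k=\Omega(a/\eta)$. They use $O(k(1+\log a))$ minimum cuts.

### New results

All constants are absolute, and $\tilde O$ hides powers of $\log n$. The algorithms are randomized, use real arithmetic, and succeed with high probability. They are given $k$ but no eigenvalues.

**Theorem 1.** There is a constant $c>0$ with the following property. If $\varepsilon:=\lambda_k/\lambda_{k+1}\le c$, then in time $\tilde O(m)$ one can find a $k$-family $C$ satisfying (a) and (b).

(a) We have
$$\max_i\phi(C_i)=O\Big(\frac{\lambda_k}{\sqrt{\lambda_{k+1}}}\Big),\qquad \|P-Q_C\|^2=O(\varepsilon),\qquad \operatorname{vol}\Big(V\setminus\bigcup_iC_i\Big)=O(\varepsilon)\operatorname{vol}V.$$

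(b) Every $k$-family $S$ with $\max_i\phi(S_i)\le c\lambda_{k+1}$ can be relabelled so that, for all $i$,
$$\frac{\operatorname{vol}(C_i\triangle S_i)}{\operatorname{vol}S_i}=O\Big(\frac{\phi(S_i)}{\lambda_{k+1}}\Big),\qquad \phi(C_i)=O\Big(\frac{\phi(S_i)}{\sqrt{\lambda_{k+1}}}\Big).$$

The recovery results in the table assume that a good partition exists. Part (a) deduces the existence of the clusters from the spectrum alone. It also shows that a constant eigengap removes all dependence on $k$ from the inequalities of [8] and [9].

**Theorem 2.** If $\Upsilon\ge2/c$, then in time $\tilde O(m)$ one can find a partition $A_1,\dots,A_k$ of $V$ with the following property. Every partition $S$ attaining $\rho(k)$ can be relabelled so that, for all $i$,
$$\operatorname{vol}(A_i\triangle S_i)=O(1/\Upsilon)\operatorname{vol}S_i,\qquad \phi(A_i)\le\phi(S_i)+O(1/\Upsilon).$$

**Theorem 3.** Let $1/\eta\le\mathrm{poly}(n)$ be a positive integer, and suppose $\lambda_{k+1}\ge2\phi_k/(c\eta)$. Then a $k$-family of maximum conductance at most $(1+\eta)\phi_k$ can be found in time $\tilde O(m)$ plus $\lceil\log_2k\rceil+1$ minimum cuts in networks of size $O(m)$. By [11], the total time is $m^{1+o(1)}$.

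Section 7 shows that the error in Theorem 2 and the conductance bound in Theorem 1(a) are optimal up to constants. Our algorithm replaces $k$-means by a different rounding, so we make no new claim about $k$-means itself. We have not optimized constants, and our $c$ is extremely small.

**Approach.** Under an eigengap, a suitable resolvent $(I+tL)^{-1}$ is a Markov operator close to a projection. Section 3 shows that any such operator is close to averaging over disjoint sets. The resolvent is also given by a Schur complement, so it has a sparse approximation that can be computed quickly. Section 4 finds the clusters in that sparse graph, and Section 5 transfers them back to $G$.

## 2. Preliminaries

A *kernel* is a self-adjoint operator $M$ with nonnegative entries and $M1=1$. We view it as a graph with loops, with weights $m_{uv}=\langle1_u,M1_v\rangle$ and degrees $d_u$. Define
$$M(X,Y)=\langle1_X,M1_Y\rangle,\qquad \ell_M(X)=M(X,V\setminus X),$$
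$$\mathcal E_M(f)=\langle f,(I-M)f\rangle=\sum_{\{u,v\}}m_{uv}(f(u)-f(v))^2.$$
The *$M$-conductance* of $X$ is $\ell_M(X)/\operatorname{vol}X$. For all sets $X,Y$,
$$\ell_M(X)\le\ell_M(Y)+\operatorname{vol}(X\triangle Y).\tag{1}$$
The graph $G$ is the kernel $I-L$, and we write $\mathcal E$ for its energy.

We use the standard Cheeger sweep: the support of a nonzero $f\ge0$ contains a nonempty set of $M$-conductance at most $\sqrt{2\mathcal E_M(f)/\|f\|^2}$. We also use the Johnson–Lindenstrauss lemma, the power method, and two algorithmic results.

* **Linear systems [12].** A symmetric diagonally dominant system with $s$ nonzero entries can be solved to relative error $\xi$ in the energy norm in time $\tilde O(s\log(1/\xi))$.
* **Schur complements [13].** Given a connected weighted graph with $s$ edges, a vertex subset $U$ and a constant $0<\xi\le1/2$, one can compute in time $\tilde O(s)$ a graph on $U$ with $\tilde O(|U|)$ edges. With high probability, its Laplacian quadratic form is within a factor $e^{\pm\xi}$ of the Schur complement onto $U$.

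**Lemma 4.** Let $M$ be a kernel with $I-M\succeq\frac12(I-P)$. If every set of a $k$-family $S$ has $M$-conductance at most $h$, then $\|P-Q_S\|^2\le4h$.

*Proof.* For $f=\sum_ia_i1_{S_i}$,
$$\tfrac12\|(I-P)f\|^2\le\mathcal E_M(f)\le2\sum_ia_i^2\ell_M(S_i)\le2h\|f\|^2.$$
Orthogonal projections of equal rank satisfy $\|P-Q_S\|=\|(I-P)Q_S\|$. ∎

The next lemma is a two-valued form of the step-function idea of [9].

**Lemma 5.** Let $M$ be a kernel, $A\subseteq V$ and $g:V\to\mathbb R$. Put $a=\|g-1_A\|^2$ and $e=\mathcal E_M(g)$. For some $s\in[1/2,2/3]$, the set $X=\{g>s\}$ satisfies
$$\operatorname{vol}(X\triangle A)\le9a,\qquad \ell_M(X)\le4e+36\sqrt{ae}.$$

*Proof.* For every such $s$ we have $|g-1_A|\ge1/3$ on $X\triangle A$. This gives the first bound.

Choose $s$ uniformly, and let $Z=\{1/3\le g\le5/6\}$, so $\operatorname{vol}Z\le36a$. A cut edge with no endpoint in $Z$ has $|g(u)-g(v)|\ge1/2$, so these edges weigh at most $4e$ in total. Any edge is cut with probability at most $6|g(u)-g(v)|$. By Cauchy–Schwarz, the edges meeting $Z$ contribute at most $6\sqrt{e\operatorname{vol}Z}\le36\sqrt{ae}$ in expectation. ∎

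## 3. Kernels close to a projection

Fix a kernel $M$ and write $\ell=\ell_M$. Let $h_r$ be the minimum, over $r$-families, of the largest $M$-conductance.

We add one set at a time. Each addition loses a constant factor, and the spectral gap then undoes the loss. Inequality (2) below is the boundary inequality for cores that Li [8] uses and credits to Lau. Related arguments appear in [14].

**Lemma 6.** If $r\ge1$ and $I-M$ has at least $r+1$ eigenvalues that are at most $\nu$, then $h_{r+1}\le4h_r+3\sqrt{2\nu}$.

*Proof.* Put $h=h_r$. Take an optimal family $A_1,\dots,A_r$, and shrink each set to an inclusion-minimal nonempty set of $M$-conductance at most $h$. For nonempty $T\subseteq A_i$,
$$h\operatorname{vol}(A_i\setminus T)\le\ell(A_i\setminus T)=\ell(A_i)-M(T,V\setminus A_i)+M(T,A_i\setminus T).$$
Hence, for every $T\subseteq A_i$,
$$M(T,V\setminus A_i)\le h\operatorname{vol}T+M(T,A_i\setminus T).\tag{2}$$

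Let $\operatorname{med}_i(f)$ be the midpoint of the interval of degree-weighted medians of $f$ on $A_i$. It is odd in $f$ and 1-Lipschitz in the supremum norm. Apply the Borsuk–Ulam theorem to $(\operatorname{med}_1,\dots,\operatorname{med}_r)$ on the unit sphere of the span of the first $r+1$ eigenfunctions of $I-M$. We get a unit vector $f$ with $\mathcal E_M(f)\le\nu$ and all $r$ medians zero.

Since $\mathcal E_M(f_+)+\mathcal E_M(f_-)\le\mathcal E_M(f)$, sweeping $f_+$ or $f_-$ gives a nonempty set $Y$ with
$$\ell(Y)\le\sqrt{2\nu}\operatorname{vol}Y,\qquad \operatorname{vol}(Y\cap A_i)\le\tfrac12\operatorname{vol}A_i\quad\text{for all }i.$$
Put $Y_i=Y\cap A_i$ and $Y_0=Y\setminus\bigcup_iA_i$. By (2),
$$\sum_{i=0}^r\ell(Y_i)\le\ell(Y)+2\sum_{i=1}^rM(Y_i,V\setminus A_i)\le3\ell(Y)+2h\operatorname{vol}Y.$$
So some nonempty $Y_i$ has $M$-conductance at most $\theta=2h+3\sqrt{2\nu}$.

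If $i=0$, add $Y_0$ to the family. Otherwise split $A_i$ into $Y_i$ and $A_i\setminus Y_i$. The second part has at least half the volume of $A_i$, and $\ell(A_i\setminus Y_i)\le\ell(A_i)+\ell(Y_i)$. Its $M$-conductance is therefore at most $2h+\theta$. ∎

**Theorem 7.** Let $0\le\nu,\gamma\le10^{-6}$. Suppose a kernel $M$ has $k$ eigenvalues in $[1-\nu,1]$ and all others in $[0,\gamma]$. Then $h_k\le6000\nu$.

*Proof.* We first show that
$$h_r\le1/18\quad\Longrightarrow\quad h_r\le6000\nu.\tag{3}$$
Let $A_1,\dots,A_r$ attain $h=h_r$, and put $g_i=M1_{A_i}$. On the spectrum of $M$ we have $(1-x)^2\le1-x$ and $x^2(1-x)\le\nu+\gamma^2(1-x)$. Therefore
$$\|g_i-1_{A_i}\|^2\le h\operatorname{vol}A_i,\qquad \mathcal E_M(g_i)\le(\nu+\gamma^2h)\operatorname{vol}A_i.$$

Lemma 5 gives sets $X_i\subseteq\{g_i>1/2\}$ with $\operatorname{vol}X_i\ge(1-9h)\operatorname{vol}A_i\ge\frac12\operatorname{vol}A_i$. They are disjoint, because $g_i\ge0$ and $\sum_ig_i\le1$. So they form an $r$-family, and the optimality of $h$ gives
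$$h\le8(\nu+\gamma^2h)+72\sqrt{h(\nu+\gamma^2h)}\le8\nu+72\sqrt{h\nu}+80\gamma h.$$
Since $72\sqrt{h\nu}\le h/2+2592\nu$, this proves (3).

Now $h_1=0$. If $r<k$ and $h_r\le6000\nu$, Lemma 6 gives $h_{r+1}\le24000\nu+3\sqrt{2\nu}<1/18$. By (3), $h_{r+1}\le6000\nu$. Induction finishes the proof. ∎

## 4. Finding the clusters of a sparse kernel

In this section $M$ is a positive semidefinite kernel, given explicitly with $\tilde O(n)$ nonzero entries.

Call $X$ *cohesive* if $M1_X(u)\ge0.9$ for every $u\in X$. Unions of cohesive sets are cohesive, so each set has a largest cohesive subset, its *core*. Repeatedly deleting violating vertices computes the core in time linear in the number of incident edges.

Suppose $\|M-Q_S\|\le\beta$ for a $k$-family $S$, and put
$$\sigma(Y)=\max_j\frac{\operatorname{vol}(Y\cap S_j)}{\operatorname{vol}S_j}.$$
Since $\langle1_X,Q_S1_Y\rangle=\sum_j\operatorname{vol}(X\cap S_j)\operatorname{vol}(Y\cap S_j)/\operatorname{vol}S_j$, we have
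$$M(X,Y)\le(\sigma(Y)+\beta)\operatorname{vol}X\qquad\text{if }Y\subseteq X,\tag{4}$$
$$M(Y,Y)\ge(\sigma(Y)-\beta)\operatorname{vol}Y\qquad\text{if }Y\subseteq S_j.\tag{5}$$
When $\beta\le0.01$, inequality (4) shows that
$$\text{every nonempty cohesive set }X\text{ has }\sigma(X)\ge0.89.\tag{6}$$

**Lemma 8.** Let $Y\subseteq S_j$ with $\sigma(Y)\ge1-\delta$, where $\delta+\beta\le10^{-3}$. Passing from $Y$ to its core deletes volume at most $20(\delta+\beta)\operatorname{vol}S_j$.

*Proof.* By (5), $\ell_M(Y)\le(\delta+\beta)\operatorname{vol}S_j$. Let $T_s$ be the set of the first $s$ deleted vertices. Each deleted vertex sends more than a tenth of its degree outside $Y$ or to vertices deleted earlier. By (4),
$$\tfrac1{10}\operatorname{vol}T_s\le\ell_M(Y)+M(T_s,T_{s-1})\le(\delta+\beta)\operatorname{vol}S_j+(\sigma(T_{s-1})+\beta)\operatorname{vol}T_s.$$
If the claimed bound holds for $T_{s-1}$, then $\sigma(T_{s-1})+\beta\le1/20$, so it also holds for $T_s$. ∎

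### 4.1 The procedure Find

Set $\beta=10^{-8}$ in this subsection. Let $q(x)=\Pr[\mathrm{Bin}(p,x)>p/2]$, a polynomial of degree at most $p$ that maps $[0,1]$ into itself. By Hoeffding's inequality, some $p=O(\log n)$ gives $q^2\le\beta/n$ on $[0,1/4]$ and $q^2\ge1-\beta$ on $[3/4,1]$.

Start with $W=V$ and perform $O(\log n)$ rounds of the following steps.

1. **Embed.** Let $M_W$ be the principal submatrix of $M$ on $W$. Put $\Phi=q(M_W)$ and $F(u)=\Phi1_u/d_u$. Compute a Johnson–Lindenstrauss sketch $x(u)\in\mathbb R^{O(\log n)}$ that preserves the norms and pairwise distances of the $F(u)$ within a factor $1\pm0.1$.

2. **Carve.** Say that $v$ is *near* $u$ if $\|x(v)-x(u)\|\le\|x(u)\|/8$. Order $W$ by independent exponential clocks with rates $d_u\|x(u)\|^2$, putting zero rates last. Go through the vertices in this order. If $u$ is unassigned, form a new *piece* from all vertices reachable from $u$, in the graph of $M$, through unassigned vertices of $W$ near $u$. Mark the vertices of the piece as assigned for this round.

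3. **Trim.** Output every nonempty core of a piece, and remove these cores from $W$.

The sampling weights come from [1], and (8) below is the spreading bound of [7]. Carving in random order goes back to [15]. Removing clusters in stages also appears in [4, 8, 16].

**Proposition 9.** Find runs in time $\tilde O(n)$ and outputs disjoint nonempty cohesive sets. If $\|M-Q_S\|\le10^{-8}$ for some $k$-family $S$, then with high probability it outputs exactly $k$ sets.

*Proof.* We have $\langle F(u),f\rangle=(\Phi f)(u)$. So the sketch is obtained by applying $\Phi$ to $O(\log n)$ Gaussian vectors. Carving and trimming scan each edge $O(1)$ times per round. This proves the first claim.

Each sketch is accurate with high probability, and we analyze the process up to the first failure, if there is one. For an accurate sketch,
$$\|F(v)-F(u)\|\le\tfrac1{10}\|F(u)\|\ \Longrightarrow\ v\text{ is near }u\ \Longrightarrow\ \|F(v)-F(u)\|\le\tfrac16\|F(u)\|.\tag{7}$$

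Let $K_j$ be the core of $S_j$. By Lemma 8, $\sigma(K_j)\ge1-20\beta$. We maintain a set $J\subseteq[k]$, initially $[k]$, with the following invariant:

* $K_j\subseteq W$ for every $j\in J$.
* The sets output so far correspond bijectively to $[k]\setminus J$, and the set for $i$ contains at least $0.89$ of the volume of $S_i$.

If $J$ is empty, (6) shows that nothing more is output. So consider a round with $J\ne\emptyset$.

*Geometry of the embedding.* The compression of $Q_S$ to $W$ has, apart from zeros, the eigenvalues $\operatorname{vol}(S_j\cap W)/\operatorname{vol}S_j$. These are at least $1-20\beta$ for $j\in J$ and at most $0.11$ otherwise. By Weyl's inequality, $M_W$ has $|J|$ eigenvalues in $[3/4,1]$ and the rest in $[0,1/4]$.

Define the *mass* of $X\subseteq W$ by $\tau(X)=\sum_{u\in X}d_u\|F(u)\|^2$. Then
$$\tau(W)=\operatorname{tr}\Phi^2\le|J|+\beta.$$
For every vector $z$,
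$$\tau\big(\{u:\|F(u)-z\|\le\|z\|/4\}\big)\le16/15.\tag{8}$$
This is trivial for $z=0$. Otherwise put $f=z/\|z\|$. Each $u$ in the set has $\langle F(u),f\rangle^2\ge\frac{15}{16}\|F(u)\|^2$, while $\sum_ud_u\langle F(u),f\rangle^2=\|\Phi f\|^2\le1$.

For nonempty $T\subseteq W$, the weighted mean of $F$ on $T$ is $z_T=\Phi1_T/\operatorname{vol}T$. On the spectrum of $M_W$ we have $q(x)^2\ge(4x-1)/3-\beta$. Hence
$$\tau(T)\ge\|z_T\|^2\operatorname{vol}T\ge\frac13\Big(\frac{4M(T,T)}{\operatorname{vol}T}-1\Big)-\beta.\tag{9}$$

*The invariant is preserved.* Let $X$ be a set output in this round. By (7) and (8), $\tau(X)\le16/15$.

Suppose $T=X\cap K_j$ is nonempty for some $j\in J$. On $T$ we have $M1_T\ge M1_X+M1_{K_j}-1\ge0.8$, so (9) gives $\tau(T)>0.7$. Thus $X$ meets at most one $K_j$ with $j\in J$.

By (6), $X$ contains $0.89$ of some $S_i$. Since $X\subseteq W$, this forces $i\in J$, and $X$ meets $K_i$. Disjoint output sets give different indices $i$. Removing these indices from $J$ restores the invariant.

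*Progress.* For $j\in J$, put $z_j=z_{K_j}$. By (5) and (9), $\|z_j\|^2\operatorname{vol}K_j\ge1-29\beta$. Therefore
$$\sum_{j\in J}\sum_{u\in K_j}d_u\|F(u)-z_j\|^2\le\tau(W)-(1-29\beta)|J|\le30\beta|J|.$$
At least half of the indices $j\in J$ have inner sum at most $60\beta$. Fix such a $j$, and let
$$Y=\{u\in K_j:\|F(u)-z_j\|\le\|z_j\|/25\}.$$

Markov's inequality gives $\operatorname{vol}(K_j\setminus Y)\le38000\beta\operatorname{vol}K_j$. By Lemma 8, the core of $Y$ is nonempty. Let $H$ be a connected component of this core in the graph of $M$. Then $H$ is cohesive, so (6) gives $\operatorname{vol}H\ge0.89\operatorname{vol}S_j$. Consequently
$$\tau(H)\ge0.89\,(24/25)^2(1-29\beta)>0.8.$$
For $u,v\in H$ we have $\|F(v)-F(u)\|\le\|F(u)\|/12$, so $v$ is near $u$.

Let $N\supseteq H$ be the set of $u\in W$ such that some $v\in H$ is near $u$. For such $u$ and $v$, (7) gives $\|F(u)-F(v)\|\le\|F(v)\|/5$. It follows that
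$$\|F(u)-z_j\|\le\big(\tfrac{26}{125}+\tfrac1{25}\big)\|z_j\|\le\|z_j\|/4.$$
So $\tau(N)\le16/15$ by (8). The first clock in $N$ therefore belongs to $H$ with probability at least
$$\frac{0.81\cdot0.8}{1.21\cdot16/15}>\frac12.$$

In that event, all of $H$ is unassigned when this clock rings, and the new piece contains $H$. Its core also contains $H$, and so meets $K_j$. Thus $j$ leaves $J$.

Each round therefore multiplies the expected size of $J$ by at most $3/4$. After $O(\log n)$ rounds, $J$ is empty with high probability. ∎

### 4.2 The procedure Grow

Given $k$ disjoint nonempty cohesive sets $X_i$, start with $B_i=X_i$. While some $u\notin\bigcup_jB_j$ has $M1_{B_i}(u)\ge2/3$ for some $i$, add $u$ to $B_i$. Updating counters at the neighbours of each added vertex implements this in time $\tilde O(n)$.

**Lemma 10.** Every $k$-family $S$ with $\|M-Q_S\|\le0.01$ can be relabelled so that $\operatorname{vol}(B_i\triangle S_i)\le7\ell_M(S_i)$ for all $i$.

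*Proof.* At termination $B_i=\{M1_{B_i}\ge2/3\}$. Here we use that a vertex of another $B_j$ sends at most a third of its degree to $B_i$.

By (6) and disjointness, we can relabel $S$ so that $X_i$ contains $0.89$ of $S_i$ for every $i$. Then both $T=B_i\setminus S_i$ and $T'=S_i\setminus B_i$ have $\sigma\le0.11$. By (4),
$$\tfrac23\operatorname{vol}T\le M(T,B_i)\le\ell_M(S_i)+M(T,T)\le\ell_M(S_i)+0.12\operatorname{vol}T,$$
$$\tfrac13\operatorname{vol}T'\le M(T',V\setminus B_i)\le\ell_M(S_i)+M(T',T')\le\ell_M(S_i)+0.12\operatorname{vol}T'.$$
Hence $\operatorname{vol}T\le2\ell_M(S_i)$ and $\operatorname{vol}T'\le5\ell_M(S_i)$. ∎

## 5. Proof of Theorem 1

Put $\lambda=\lambda_{k+1}$, $\gamma=10^{-22}$ and $c=\gamma^2/2$.

### 5.1 A sparse resolvent

For $t\ge1$, let
$$R_t=(I+tL)^{-1}=\frac1{1+t}\sum_{j\ge0}\Big(\frac t{1+t}\Big)^j(I-L)^j.$$
This is a positive semidefinite kernel. Write $\ell_t=\ell_{R_t}$. Completing the square gives
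$$\mathcal E_{R_t}(f)=\min_g\big(\|g-f\|^2+t\,\mathcal E(g)\big),\tag{10}$$
with the minimum at $g=R_tf$. In particular, $\ell_t(X)$ is nondecreasing in $t$, and $\ell_t(X)\le t\,\partial X$.

Take a copy of $G$ with its weights multiplied by $t$, and join each $u\in V$ to its copy by an edge of weight $d_u$. By (10), $\mathcal E_{R_t}$ is the Schur complement of this graph onto $V$. Apply [13] to each component and rescale. In time $\tilde O(m)$ we obtain a graph with $\tilde O(n)$ edges whose energy lies between $(1-\gamma)\mathcal E_{R_t}$ and $\mathcal E_{R_t}$.

The degree of $u$ in this graph is at most $\mathcal E_{R_t}(1_u)\le d_u$. Adding loops therefore gives a sparse kernel $M_t$ with
$$M_t\succeq R_t\succeq0,\qquad \|M_t-R_t\|\le\gamma,\qquad \ell_{M_t}\le\ell_t.$$

### 5.2 Choosing the scale

For $t=1,2,4,\dots$, construct $M_t$ and run Find. If it returns exactly $k$ sets, run Grow to obtain a family $B$. Then test $\|M_t-Q_B\|$ by the power method, accepting if it is at most $1/1000$ and rejecting if it exceeds $1/500$. Either answer is allowed in between. Stop at the first acceptance.

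Let $t^*$ be the power of two in $[1/(\gamma\lambda),2/(\gamma\lambda))$. Nonzero eigenvalues of $L$ are at least $1/\mathrm{poly}(n)$, so $\log t^*=O(\log n)$. We show that with high probability the loop stops by $t^*$.

Put $\nu=t^*\lambda_k\le2\varepsilon/\gamma\le\gamma$. The kernel $R_{t^*}$ has $k$ eigenvalues in $[1-\nu,1]$ and the rest in $[0,\gamma]$. Theorem 7 gives a $k$-family $S^*$ with
$$\ell_{t^*}(S_i^*)\le6000\nu\operatorname{vol}S_i^*\quad\text{for all }i.\tag{11}$$
By Lemma 4, $\|M_{t^*}-Q_{S^*}\|\le2\gamma+\sqrt{24000\gamma}<10^{-8}$. So Find returns $k$ sets at scale $t^*$.

By Lemma 10, (1) and (11), each resulting $B_i$ has $R_{t^*}$-conductance at most $54000\gamma$. Lemma 4 then gives $\|M_{t^*}-Q_B\|\le2\gamma+\sqrt{216000\gamma}<1/1000$, so the test accepts.

From now on, $t\le t^*$ is the accepted scale and $B$ is its family. We have $\|R_t-Q_B\|\le1/500+\gamma$, and $Q_B$ has rank $k$. By Weyl's inequality, the top $k$ eigenvalues of $R_t$ are within $1/500+\gamma$ of $1$, and the others are within that distance of $0$. Therefore
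$$\|M_t-P\|\le\frac1{200},\qquad I-R_t\succeq\tfrac12(I-P),\qquad \frac1\lambda\le t\le\frac2{\gamma\lambda}.\tag{12}$$

Call a $k$-family $S$ *good* if $\ell_t(S_i)\le6000\gamma\operatorname{vol}S_i$ for all $i$. The family $S^*$ is good because $\ell_t\le\ell_{t^*}$. Every family in Theorem 1(b) is good because $t\phi(S_i)\le\gamma$.

For good $S$, Lemma 4 and (12) give $\|M_t-Q_S\|\le0.01$. By Lemma 10 and (1), after relabelling,
$$\operatorname{vol}(B_i\triangle S_i)\le7\ell_t(S_i),\qquad \ell_t(B_i)\le8\ell_t(S_i).\tag{13}$$

### 5.3 Rounding in G

We would like to apply Lemma 5 to each $g_i=R_t1_{B_i}$, but we cannot afford $k$ global linear solves. We first confine the problems to disjoint regions, using the binary-label idea behind isolating cuts [17].

Give the indices $i$ distinct labels of $\lceil\log_2k\rceil$ bits. Let $U_b$ be the union of the $B_i$ whose $b$-th bit is 1. Compute each $R_t1_{U_b}$ to entrywise error $0.1$, and round its entries to the nearer of 0 and 1. This gives each vertex a bit string. Let $D_i$ be the set of vertices whose string is the label of $i$.

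The sets $D_i$ are disjoint. If $g_i(u)\ge2/3$, then $R_t1_{U_b}(u)$ is at least $2/3$ when bit $b$ of $i$ is 1, and at most $1/3$ otherwise. Hence $D_i\supseteq\{g_i\ge2/3\}$.

Let $\Psi_i(g)=\|g-1_{B_i}\|^2+t\,\mathcal E(g)$, so that $\Psi_i(g_i)=\ell_t(B_i)$ by (10). The map $s\mapsto(3s-2)_+$ is 3-Lipschitz and fixes 0 and 1. So $(3g_i-2)_+$ is supported on $D_i$ and has $\Psi_i\le9\ell_t(B_i)$.

We now compute a function $\hat g_i$ supported on $D_i$ with
$$\Psi_i(\hat g_i)\le10\,\ell_t(B_i).$$
If $\partial B_i=0$, take $\hat g_i=1_{B_i}=g_i$. Otherwise $\ell_t(B_i)\ge\frac t{1+2t}\partial B_i\ge\frac13$. It then suffices to minimize $\Psi_i$ over functions supported on $D_i$ to additive error $1/3$. This is a symmetric diagonally dominant system, solved to inverse-polynomial accuracy. The systems have total size $O(m)$, so the total time is $\tilde O(m)$.

Let $C_i\subseteq D_i$ be the level set $\{\hat g_i>s\}$, $s\in[1/2,2/3]$, with the smallest boundary in $G$. Lemma 5 for the kernel $I-L$ gives
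$$\operatorname{vol}(C_i\triangle B_i)\le90\,\ell_t(B_i),\qquad \partial C_i\le400\,\ell_t(B_i)/\sqrt t.$$
Together with (13) and (1), every good family $S$ satisfies
$$\operatorname{vol}(C_i\triangle S_i)\le727\,\ell_t(S_i),\qquad \ell_t(C_i)\le728\,\ell_t(S_i),\qquad \partial C_i\le3200\,\ell_t(S_i)/\sqrt t.\tag{14}$$
In particular $\operatorname{vol}C_i\ge\frac12\operatorname{vol}S_i$, so $C$ is a $k$-family.

Part (b) follows from (14), since $\ell_t(S_i)\le t\,\partial S_i$ and $t=O(1/\lambda)$.

For part (a), take $S=S^*$. By (11), $\ell_t(S_i^*)=O(\varepsilon)\operatorname{vol}S_i^*$. Since $t\ge1/\lambda$, (14) gives
$$\phi(C_i)=O(\varepsilon\sqrt\lambda)=O(\lambda_k/\sqrt\lambda).$$
It also shows that each $C_i$ has $R_t$-conductance $O(\varepsilon)$, so $\|P-Q_C\|^2=O(\varepsilon)$ by Lemma 4. Finally $P1=1$, so the uncovered volume equals $\|(P-Q_C)1\|^2=O(\varepsilon)\operatorname{vol}V$. ∎

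## 6. Proofs of Theorems 2 and 3

**Proof of Theorem 2.** We have $\lambda_k\le2\rho(k)\le c\lambda_{k+1}$, so Theorem 1 applies. Let $S$ be an optimal partition. After relabelling, $\operatorname{vol}(C_i\triangle S_i)=O(1/\Upsilon)\operatorname{vol}S_i$ and $\operatorname{vol}C_i\ge\frac12\operatorname{vol}S_i$.

It remains to distribute $Z=V\setminus\bigcup_iC_i$. We may assume $Z\neq\emptyset$. Then
$$\frac1{\operatorname{vol}V}\le\theta^*:=\max_i\frac{\operatorname{vol}(S_i\cap Z)}{\operatorname{vol}C_i}=O(1/\Upsilon).$$

For a guess $\theta$, give bin $i$ capacity $2\theta\operatorname{vol}C_i$. Process $Z$ in nonincreasing order of degree. Put each vertex in the bin with the most remaining capacity, and fail if it does not fit.

This succeeds whenever $\theta\ge\theta^*$. To see this, consider a vertex $u$ and let $I_u=\{i:\theta\operatorname{vol}C_i\ge d_u\}$. The vertex $u$ and all earlier vertices have degree at least $d_u$, so they lie in sets $S_i$ with $i\in I_u$. Thus $I_u$ is nonempty, and their total volume is at most $\theta\sum_{i\in I_u}\operatorname{vol}C_i$. Some bin in $I_u$ is therefore at most half full, and $u$ fits in it.

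Try $\theta=2^j/\operatorname{vol}V$ for $j=0,1,\dots$. The first success has $\theta\le2\theta^*$, and with a heap the total time is $\tilde O(n)$. Let $A_i$ be $C_i$ together with bin $i$. Then $e_i:=\operatorname{vol}(A_i\triangle S_i)=O(1/\Upsilon)\operatorname{vol}S_i$. By (1),
$$\partial A_i\le\partial S_i+e_i\le\phi(S_i)\operatorname{vol}A_i+2e_i.$$
Dividing by $\operatorname{vol}A_i\ge\frac12\operatorname{vol}S_i$ gives the conductance bound. ∎

**Proof of Theorem 3.** We combine flow improvement [18] with isolating cuts [17]. Since $\lambda_k\le2\phi_k\le c\lambda_{k+1}$, we may compute $t$, $B$ and the sets $U_b$ as in Section 5. Let $S$ attain $\phi_k$. By (12), $t\phi(S_i)\le\gamma\eta$. So $S$ is good, and (13) gives $\operatorname{vol}(B_i\triangle S_i)\le7t\,\partial S_i$.

Put $\alpha=\eta/(28t)$ and $c_U(X)=\partial X+\alpha\operatorname{vol}(X\triangle U)$. Minimizing $c_U$ is a minimum cut problem. For $U\subseteq U'$,
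$$c_U(X\cap Y)+c_{U'}(X\cup Y)\le c_U(X)+c_{U'}(Y).$$
This follows from submodularity of $\partial$ and a vertex-by-vertex check of the volume terms. Taking $U=U'$ shows that $c_U$ has a unique minimal minimizer $\Gamma(U)$. The general case shows that $\Gamma(U)$ lies in every minimizer of $c_{U'}$.

For each bit $b$, compute a minimizer $Y_b$ of $c_{U_b}$. Its complement minimizes $c_{V\setminus U_b}$. So $\Gamma(B_i)$ lies in $Y_b$ if bit $b$ of $i$ is 1, and in $V\setminus Y_b$ otherwise. Intersecting these sets over $b$ gives disjoint regions $E_i\supseteq\Gamma(B_i)$.

The problems of minimizing $c_{B_i}$ over subsets of $E_i$ are independent and have total size $O(m)$. One further minimum cut solves them all. The solutions $X_i$ are disjoint, and each is a global minimizer of $c_{B_i}$.

Put $a_i=(1+\eta/4)\partial S_i/\operatorname{vol}B_i$ and $e_i=\operatorname{vol}(X_i\triangle B_i)$. Since $\operatorname{vol}B_i\ge(1-\eta/4)\operatorname{vol}S_i$, we have $a_i\le(1+\eta)\phi(S_i)<\alpha$. By optimality of $X_i$,
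$$\partial X_i+\alpha e_i\le c_{B_i}(S_i)\le a_i\operatorname{vol}B_i.$$
Hence $e_i<\operatorname{vol}B_i$, so $X_i$ is nonempty. Moreover
$$\partial X_i\le a_i(\operatorname{vol}B_i-e_i)\le a_i\operatorname{vol}X_i.$$
Thus $\phi(X_i)\le(1+\eta)\phi(S_i)$ for every $i$. ∎

## 7. Sharpness

Consider a star with $r$ unit edges, with loops added so that each leaf has degree $s\ge3$. Its eigenvalues are $0$, then $1/s$ with multiplicity $r-1$, and $1+1/s$.

**The error $1/\Upsilon$ is optimal.** Take $r=2$, and add $k-2$ isolated vertices with loops of weight $s$. Every $k$-partition leaves some vertex of the star as a singleton, so $\rho(k)\ge1/s$. Joining the hub to either leaf attains this bound. So there are two distinct optimal partitions, and $\Upsilon=s+1$.

An error of at most $1/\Upsilon$ allows a symmetric difference of volume at most $(s+2)/(s+1)<2$. Every vertex has degree at least 2. An output with this error would therefore have to equal both partitions.

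**The eigengap hypothesis is strictly weaker.** Take $r=k\ge s$. Then $\lambda_{k+1}/\lambda_k=s+1$ is as large as we like. In every $k$-partition, the hub's part contains at most one leaf, so its conductance is at least $(k-1)/(k+s)\ge1/3$. Hence $\Upsilon\le4$. This also shows that the sets in Theorem 1 cannot be required to cover $V$.

**The bound $\lambda_k/\sqrt{\lambda_{k+1}}$ is optimal.** Take a path with $p\ge2$ unit edges, and add loops so that its two ends have degree $s\gg p+k$. Add $k-2$ isolated vertices with unit loops.

A linear test function on the path gives $\lambda_k=O(1/(ps))$. Interlacing with the interior of the path gives $\lambda_{k+1}=\Omega(1/p^2)$. So Theorem 1 applies. The graph has only $k-1$ components, so every $k$-family contains a set with nonzero boundary. Therefore
$$\phi_k\ge1/\operatorname{vol}V=\Omega(1/s)=\Omega\big(\lambda_k/\sqrt{\lambda_{k+1}}\big).$$
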